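\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\def\CC{\mathbf{C}}
\def\RR{\mathbf{R}}
\def\QQ{\mathbf{Q}}
\def\ZZ{\mathbf{Z}}
\def\HH{\mathbf{H}}
\def\TT{\mathbf{T}}
\def\one{\mathbf{1}}
\def\transp{^{\mathsf{T}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\title[Sharp multiplicity estimates]{Sharp multiplicity estimates for the higher Ramanujan equations}
\author{Claude}
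\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fonseca proved that the solution $\varphi_g:\HH_g\to B_g(\CC)$ of the higher Ramanujan equations has Zariski-dense image and graph, and that every leaf of the associated foliation is Zariski-dense. We give quantitative forms of these results. For $g\ge2$, a non-zero polynomial function of degree $d$ on $B_g$ vanishes along $\varphi_g$ to order $O(d^{4-2/(g+1)})$, at every point of $\HH_g$ and at the cusp, and its size on any ball satisfies the corresponding lower bound. For polynomials in $(\tau,\varphi(\tau))$, where $\varphi$ is an arbitrary solution, the order is $O(d^{5-2/(g+1)})$, uniformly in the solution and in the point. Both exponents are optimal, and special points are not excluded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} Let $B_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g$ with a symplectic-Hodge basis, and let $v_{kl}$ be the higher Ramanujan vector fields on it. In \cite{fonseca17}, Fonseca constructs a distinguished solution $\varphi_g:\HH_g\to B_g(\CC)$, defined on the whole Siegel upper half-space, of the system
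\begin{align}\label{hre}
\frac{1}{2\pi i}\frac{\partial\varphi}{\partial\tau_{kl}}=v_{kl}\circ\varphi,\qquad 1\le k\le l\le g.
\end{align}
For $g=1$ this solution is $(E_2,E_4,E_6)$. He proves that every leaf of the foliation spanned by the $v_{kl}$ is Zariski-dense in $B_g$, and that the graph of $\varphi_g$ is Zariski-dense in $\Sym_g\times B_g$ (\cite{fonseca17} Theorem 7.1 and Corollary 7.2). For derivatives of Siegel modular functions, a related theorem is due to Bertrand and Zudilin \cite{BZ03}.

Thus a non-zero regular function on $B_g$ cannot vanish identically along $\varphi_g$. Transcendence proofs require more, namely a bound for its order of vanishing in terms of its degree. Fix regular functions $F_1,\ldots,F_m$ on $B_g$ and put
\begin{align*}
V_d=\{P(F_1,\ldots,F_m)\mid P\in\CC[X_1,\ldots,X_m],\ \deg P\le d\},\qquad d\ge1.
\end{align*}
Since $B_g$ is quasi-affine \cite{fonseca23}, one may take for the $F_i$ the coordinates of an embedding in affine space.

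\subsection{}\label{lower} For $g=1$, Nesterenko \cite{nesterenko89}, \cite{nesterenko96} showed that a non-zero polynomial of degree $d$ in $E_2,E_4,E_6$ has order $O(d^3)$ at a given point of $\HH_1$ or at the cusp. To see what can be expected in general, set
\begin{align*}
n=\dim\HH_g=\frac{g(g+1)}2,\qquad N=\dim B_g=2g^2+g,\qquad \kappa=\frac Nn=4-\frac2{g+1}.
\end{align*}
If $N$ of the $F_i$ are algebraically independent, then $\dim V_d\gg d^N$. Vanishing to order $T$, at a point or at the cusp, imposes $O(T^n)$ linear conditions. Hence some non-zero $f\in V_d$ has order $\gg d^\kappa$ there along $\varphi_g$. If the entries of $\tau$ are added to the $F_i$, the same count gives order $\gg d^{\kappa+1}$.

The general upper bounds in the literature have exponents that grow with $g$. The estimates for trajectories of one vector field (\cite{nesterenko89}, \cite{binyamini14a}), applied to a line in $\HH_g$, lead to bounds of the order of $d^N$. For leaves of higher dimension, see Gabrielov and Khovanskii \cite{GK98} and the questions in \cite{binyamini14b} Section 6.

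\subsection{} We prove that both counts in \ref{lower} give the correct order of magnitude for every $g\ge2$. First, for every non-zero $f\in V_d$,
\begin{align}\label{intro1}
\ord_\tau(f\circ\varphi_g)\le c\,d^{\,4-2/(g+1)}.
\end{align}
Here $\tau$ is the cusp or any point of $\HH_g$, and $c$ is independent of $f$ and $d$ and locally bounded in $\tau$. We deduce this from a stronger statement (Theorem \ref{main}): for every closed ball $K\subset\HH_g$ and every compact set $K'\subset B_g(\CC)$,
\begin{align}\label{intro2}
\sup_{K'}|f|\le\exp\bigl(c\,d^{\,4-2/(g+1)}\bigr)\sup_K|f\circ\varphi_g|.
\end{align}
At points of $\HH_g$, the bound (\ref{intro1}) extends to polynomials in theta constants and their derivatives (Corollary \ref{theta}).

Second, let $\varphi$ be \emph{any} local solution of (\ref{hre}), and let $\tau_0$ be any point of its domain. For every non-zero $f$ of degree at most $d$ in $\tau$ and in the $F_i$,
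\begin{align}\label{intro3}
\ord_{\tau_0}f(\tau,\varphi(\tau))\le c\,d^{\,5-2/(g+1)},
\end{align}
where $c$ depends only on the $F_i$ (Theorem \ref{graph}). This is a sharp form of the functional version of Grothendieck's period conjecture obtained in \cite{fonseca17}. It follows from an estimate for polynomials in moduli and periods which is optimal in each of the two degrees (Theorem \ref{periods}).

\subsection{} Special subvarieties are an obstacle to the usual elimination arguments. For instance, the line $\tau=z\one_g$ is mapped by $\varphi_g$ into an algebraic subvariety of dimension $3<\kappa$. Our two proofs avoid this obstacle in different ways.

For (\ref{intro2}), we regard the torus $\operatorname{Im}\tau=t^{-1}\one_g$ as a closed horosphere in $\Sp_{2g}(\ZZ)\backslash\Sp_{2g}(\RR)$. We show that its $\delta$-neighborhood fills a fixed proportion of the space as soon as its volume allows, that is, for $t^n\delta^{N-n}\asymp1$. The proof is a count of almost symmetric integer matrices. With $\delta\asymp1/d$, the horosphere then controls all functions of degree $d$, by an adaptation of Yomdin's discrete Remez inequality \cite{yomdin11}. Convexity finishes the argument. For trajectories of a single vector field, sharp lower bounds of the type (\ref{intro2}), involving the height of the polynomial, were recently proved by Binyamini and Salant \cite{BS26} by elimination theory. A different counting problem for Lagrangian frames is studied by Kim \cite{kim26}.

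For (\ref{intro3}), we first treat a generic point. We differentiate with respect to the point, following Ein, K\"uchle and Lazarsfeld \cite{EKL95}, and compare multiplicities with degrees as in \cite{philippon86} and \cite{faltings91}. The subvarieties that arise are controlled by the Ax-Schanuel theorem of \cite{BCFN}. A generalized Wronskian, used in the manner of Shidlovsky's lemma, then carries the bound to every point.

\subsection{} Two questions are left open. We do not adjoin the functions $q_{kl}=e^{2\pi i\tau_{kl}}$, as Nesterenko does for $g=1$. Also, for a function $f\in V_d$ not involving $\tau$, we obtain the exponent $\kappa$ on the leaf $\varphi_g$, but on an arbitrary leaf (\ref{intro3}) gives only $\kappa+1$.

\begin{conj}
The estimate (\ref{intro1}) holds at every point of every leaf of the higher Ramanujan foliation.
\end{conj}

\subsection{Terminology and notations}

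\subsubsection{} Varieties are defined over $\CC$, and $g\ge2$. We write $G=\Sp_{2g}$, $\Gamma=\Sp_{2g}(\ZZ)$, and $\one=\one_g$. The subgroup of matrices $(A\ B\,;\,C\ D)\in G$ with $B=0$ is denoted by $P'$; it has dimension $N-n=g^2+n$. For $Z$ symmetric, $A\in\GL_g$ and $t>0$, we put
\begin{align*}
u(Z)=\begin{pmatrix}\one&Z\\0&\one\end{pmatrix},\qquad a(A)=\begin{pmatrix}A&0\\0&(A\transp)^{-1}\end{pmatrix},\qquad a_t=a(t^{-1/2}\one).
\end{align*}
Thus $a_tu(Z)a_t^{-1}=u(Z/t)$.

\subsubsection{} We use the following description from \cite{fonseca17} Section 6. If $\mathbf B_g\subset G(\CC)$ is the open set where $D$ is invertible and $BD^{-1}\in\HH_g$, then
\begin{align*}
B_g(\CC)=\Gamma\backslash\mathbf B_g,\qquad\varphi_g(\tau)=\Gamma u(\tau).
\end{align*}
Right multiplication by $P'$ is an algebraic action on the smooth irreducible variety $B_g$. Functions on $B_g(\CC)$ are identified with $\Gamma$-invariant functions on $\mathbf B_g$.

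\subsubsection{} For a matrix $M$, we denote by $|M|$ its operator norm and by $M_k$ its upper left $k\times k$ block. The order of a finite group $Q$ is $|Q|$, and $\|f\|_E=\sup_E|f|$. The letter $c$ denotes positive constants which may change from line to line, and $\eps>0$ is arbitrarily small. In Section \ref{sechoro}, constants depend only on $g$, $\eps$ and the parameters explicitly fixed. In the later sections they may depend on the fixed geometric data, but never on the degrees or on the polynomial.

\section{Thin neighborhoods of closed horospheres}\label{sechoro}

Let $\TT=\Sym_g(\RR)/\Sym_g(\ZZ)$, with its Haar probability measure, and put
\begin{align*}
\Sigma_t=\Gamma\,u(\Sym_g(\RR))\,a_t\subset G(\RR),\qquad P_\delta=\{p\in P'(\RR)\mid|p-\one_{2g}|\le\delta\}.
\end{align*}

\begin{theorem}\label{horo}
There are $c_0,\sigma>0$ such that, for all sufficiently small $\delta>0$ and for $t=c_0\delta^{1-\kappa}$, the image of $\Sigma_tP_\delta$ in $\Gamma\backslash G(\RR)$ has volume at least $\sigma$.
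\end{theorem}

We shall deduce this from a bound for the set of points near which the horosphere returns.

\begin{prop}\label{return}
Let $\delta>0$ be sufficiently small, and let $S\ge\delta^{-1}$ satisfy $S^n\delta^{g^2}\le1$. Let $\mathcal E$ be the set of $X\in\TT$ for which there exists $\gamma=(A\ B\,;\,C\ D)\in\Gamma$ with
\begin{align*}
0<|C|\le S,\qquad|A-XC-\one|\le\delta.
\end{align*}
Then $\vol\mathcal E\ll S^n\delta^{g^2}+\delta^{1/3}$.
\end{prop}

\subsection{Auxiliary lemmas}

Let $Q=\bigoplus_{i=1}^g\ZZ/e_i\ZZ$, with $e_1\mid\cdots\mid e_g$, be a finite abelian group. We put
\begin{align*}
w(Q)=|{\textstyle\bigwedge^2}Q|=\prod_ie_i^{g-i},\qquad s(Q)=|\Sym^2Q|=|Q|\,w(Q).
\end{align*}
Note that $|\End Q|=|Q|\,w(Q)^2$. For $b\in Q$, let $o(b)$ be its order, and let $bQ\subset\Sym^2Q$ be the subgroup of the products $bv$ with $v\in Q$. For an integer $l\ne0$, let $\nu(l)=\prod_{p\mid l}(1+1/p)$.

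\begin{lemma}\label{groups}
We have
\begin{enumerate}
\item $\sum_{b\in Q}|bQ|^{-1}\ll|Q|^\eps$;
\item $\sum_{b\in Q}|bQ|^{-1}o(b)^{-1}\le\nu(|Q|)^c$;
\item $\sum_{H}w(H)\,w(Q/H)\ll|Q|^\eps w(Q)$, where $H$ runs over the subgroups of $Q$.
\end{enumerate}
\end{lemma}

Part (3) is a version of the degree bound for Hall polynomials (\cite{macdonald95} II.4).

\begin{proof}
The projection $\Sym^2Q\to\bigoplus_i\ZZ/e_i\ZZ$ sends $bv$ to $(b_iv_i)_i$, so $|bQ|\ge\prod_io(b_i)$. A cyclic group has at most $q$ elements of order $q$. Hence the sum in (1) is at most the number of tuples of divisors $q_i\mid e_i$, which is $\ll|Q|^\eps$. The sum in (2) is at most
\begin{align*}
\sum_{q_i\mid e_i}\frac1{\operatorname{lcm}(q_1,\ldots,q_g)}\le\prod_{p\mid|Q|}\Bigl(1+\sum_{k\ge1}(k+1)^gp^{-k}\Bigr)\le\nu(|Q|)^c.
\end{align*}

For (3), consider the sequences $b_1\in Q$, $b_2\in Q/\langle b_1\rangle,\ldots$ of length $g$. Each of them generates a subgroup $H\subset Q$. Since $s(Q/\langle b\rangle)=s(Q)/|bQ|$, repeated use of (1) shows that the sum of $s(Q/H)$ over all sequences is $\ll|Q|^\eps s(Q)$.

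On the other hand, a given $H$ has $\gg|H|^{1-\eps}$ elements of maximal order, and dividing by one of them removes the largest invariant factor. The product of the orders of the successive quotients, starting with $H$, is $s(H)$. So $H$ is generated by $\gg|Q|^{-\eps}s(H)$ sequences. We obtain $\sum_Hs(H)s(Q/H)\ll|Q|^{2\eps}s(Q)$, and it remains to divide by $|Q|$.
\end{proof}

For a nonsingular integer matrix $C$ of size $k$, write $Q(C)=\ZZ^k/C\ZZ^k$. Fix a constant $c_1$. For $k\le g$, let $\mathcal C_k$ be the set of integer matrices $C$ of size $k$ such that $C_1,\ldots,C_k$ are nonsingular and
\begin{align*}
|C|\le c_1S,\qquad|C-C\transp|\le c_1S\delta,\qquad|C_l^{-1}v_l|\le c_1\quad(1\le l<k).
\end{align*}
Here $v_l\in\ZZ^l$ consists of the first $l$ entries of column $l+1$.

\begin{lemma}\label{border}
Assume that $\delta\le1\le S\delta$. For every fixed $\alpha\ge0$,
\begin{align*}
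\sum_{C\in\mathcal C_k}\frac{w(Q(C))\,\nu(\det C)^\alpha}{\prod_{l<k}|\det C_l|}\ll S^k(S\delta)^{k(k-1)/2}.
\end{align*}
\end{lemma}

\begin{proof}
We argue by induction on $k$, for all $\alpha$ at once, starting from the empty matrix. Fix $C\in\mathcal C_k$ and put $Q=Q(C)$. It suffices to prove that
\begin{align}\label{step}
\sum_{\widetilde C}w(Q(\widetilde C))\,\nu(\det\widetilde C)^\alpha\ll S(S\delta)^k\,|Q|\,w(Q)\,\nu(|Q|)^{\alpha+c},
\end{align}
where the sum is over the matrices $\widetilde C=(C\ v\,;\,y\ x)\in\mathcal C_{k+1}$.

The number $w(Q(\widetilde C))$ counts the alternating matrices $\xi=(\xi'\ \beta\,;\,-\beta\transp\ 0)$ with entries in $\QQ/\ZZ$ such that $\widetilde C\xi=0$. This equation implies
\begin{align}\label{three}
C\beta=0,\qquad C\xi'=v\beta\transp,\qquad y\xi'=x\beta\transp.
\end{align}
We choose $\beta,v,\xi',y,x$ in this order.

By the first equation, $\beta=C^{-1}b$ for a unique $b\in Q$. Lift $b$ to $\ZZ^k$ and $\xi'$ to a rational alternating matrix. The second equation becomes $vb\transp=C\xi'C\transp+EC\transp$ with $E$ integral. If $Z$ is a rational symmetric matrix with $ZC$ integral, it follows that $b\transp Zv=\tr(ZEC\transp)\in\ZZ$. Such matrices $Z$ give all the characters of $\Sym^2Q$, so $bv=0$ in $\Sym^2Q$. Each class of $Q$ contains $O(1)$ vectors with $|C^{-1}v|\le c_1$. Hence there are $\ll|Q|/|bQ|$ choices for $v$.

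There are then at most $w(Q)$ choices for $\xi'$, and $\ll(S\delta)^k$ choices for $y$, since $|y-v\transp|\le c_1S\delta$. The third equation in (\ref{three}) fixes $x$ modulo $o(b)$.

To sum over $x$, we use
\begin{align*}
\nu(\det\widetilde C)^\alpha\ll\nu(|Q|)^\alpha\sum_ee^{-1+\eps},
\end{align*}
where $e\ll S^g$ runs over the squarefree divisors of $\det\widetilde C$ prime to $|Q|$. The difference $\det\widetilde C-x\det C$ does not depend on $x$, so each such $e$ fixes $x$ modulo $e\,o(b)$. The sum over $x$ of $\nu(\det\widetilde C)^\alpha$ is therefore
\begin{align*}
\ll\nu(|Q|)^\alpha\sum_{e\ll S^g}e^{-1+\eps}\Bigl(\frac S{e\,o(b)}+1\Bigr)\ll\nu(|Q|)^\alpha\Bigl(\frac S{o(b)}+S^{g\eps}\Bigr).
\end{align*}
Finally we sum over $b$ with Lemma \ref{groups} (1) and (2). As $|Q|\ll S^g$, this gives (\ref{step}).
\end{proof}

\begin{lemma}\label{pivot}
There is a finite subset of $\GL_g(\ZZ)$ which contains, for every real symmetric matrix $M$, an element $h$ with $|\bigwedge^k(h\transp Mh)|\ll|\det(h\transp Mh)_k|$ for all $k$.
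\end{lemma}

\begin{proof}
If $M\neq0$, one of the vectors $v=\mathbf e_i$ or $v=\mathbf e_i+\mathbf e_j$ ($i\ne j$) satisfies $|v\transp Mv|\gg|M|$. Take it as the first vector of a basis of $\ZZ^g$, complete the square, and repeat with the remaining form in $g-1$ variables. There are finitely many choices in all. We obtain $h\transp Mh=L\diag(p_1,\ldots,p_g)L\transp$, where $L$ is a bounded unipotent lower triangular matrix and $|p_{k+1}|\ll|p_k|$. The $k$th exterior power has norm $\ll|p_1\cdots p_k|$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{return}}

\subsubsection{Reduction} Let $X$ and $\gamma$ be as in the statement, and put $\Theta=A-XC-\one$. Since $C\transp A$ is symmetric, so is $M=C\transp(\one+\Theta)$. Conjugating $\gamma$ by $a(h)$, with $h\in\GL_g(\ZZ)$, replaces $(C,\Theta,M)$ by $(h\transp Ch,h^{-1}\Theta h,h\transp Mh)$, and moves $X$ by an automorphism of $\TT$. By Lemma \ref{pivot}, it suffices to bound the measure of those $X$ for which $0<|C|\ll S$, $|\Theta|\ll\delta$, and $|\bigwedge^kM|\ll|\det M_k|$ for all $k$.

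We have $C=(\one+\Theta\transp)^{-1}M$, hence $|\bigwedge^kC-\bigwedge^kM|\ll\delta|\bigwedge^kM|$. For small $\delta$ this gives
\begin{align}\label{reduced}
|C-C\transp|\ll S\delta,\qquad|{\textstyle\bigwedge^k}C|\ll|\det C_k|\quad(1\le k\le g).
\end{align}
Let $r\ge1$ be the rank of $C$, put $j=g-r$, and write
\begin{align*}
C=\begin{pmatrix}C_r&Y_1\\Y_2&Y_2C_r^{-1}Y_1\end{pmatrix}.
\end{align*}
By (\ref{reduced}) and Cramer's rule, $C_r\in\mathcal C_r$ for a suitable $c_1$, and the matrices $C_r^{-1}Y_1$ and $Y_2C_r^{-1}$ are bounded. For the same reason,
\begin{align}\label{LU}
C=L\diag(p_1,\ldots,p_r,0,\ldots,0)L',\qquad p_1\cdots p_k=\det C_k,
\end{align}
where $L$ and $L'$ are bounded and unipotent, respectively lower and upper triangular.

\subsubsection{The kernels of $C$ and $C\transp$} Put $Q=Q(C_r)$. Let $Q_1\subset Q$ be the subgroup generated by the columns of $Y_1$, and let $Q_2$ be the subgroup of the classes $v$ with $Y_2C_r^{-1}v\in\ZZ^j$. As $C$ is integral, $Q_1\subset Q_2$. Write $H_1=|Q_1|$ and $H_2=|Q/Q_2|$.

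The columns of $Y_1$ and the rows of $Y_2C_r^{-1}$ define surjections
\begin{align*}
\pi_1:\ZZ^j\to Q_1,\qquad\pi_2:\ZZ^j\to\operatorname{Hom}(Q/Q_2,\QQ/\ZZ).
\end{align*}
Their kernels $\Lambda_1$ and $\Lambda_2$ are the isomorphic images of $\ker C\cap\ZZ^g$ and $\ker C\transp\cap\ZZ^g$ under projection to the last $j$ coordinates.

The symplectic relations show that $A$ maps $\ker C\cap\ZZ^g$ bijectively onto $\ker C\transp\cap\ZZ^g$, with inverse $D\transp$. On $\ker C$ we have $A=\one+\Theta$. Thus the restriction of $A$ to $\ker C$ is described by a matrix $E\in\GL_j(\RR)$ with
\begin{align*}
E\Lambda_1=\Lambda_2,\qquad|E-\one_j|\ll\delta.
\end{align*}
In particular $H_1\asymp H_2$. Since $H_1H_2\le|Q|$, we get $H_1\ll S^{r/2}$.

\subsubsection{The contribution of a pair $(C,E)$} We claim that the set of $X$ giving rise to a fixed pair $(C,E)$ has measure
\begin{align}\label{pair}
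\ll\frac{\delta^{rj+r(r+1)/2}\,w(Q_2/Q_1)}{H_1^{j+1}\prod_{k<r}|\det C_k|}.
\end{align}
Let $(X,A)$ and $(X',A')$ both give rise to $(C,E)$. Then $A-A'$ vanishes on $\ker C$, and $C\transp(A-A')$ is symmetric. Hence $A-A'=ZC$ for some real symmetric $Z$. It follows that $X-X'\in\TT_C+\mathcal B$, where
\begin{align*}
\TT_C=\{Z\in\TT\mid ZC\text{ is integral}\},\qquad\mathcal B=\{Z\in\Sym_g(\RR)\mid|ZC|\le c\delta\}.
\end{align*}
Let $\TT_C^0\subset\TT_C$ and $\mathcal B^0\subset\mathcal B$ be defined by the vanishing of the lower right $j\times j$ block. The space of real symmetric $Z$ with $ZC=0$ projects isomorphically onto the space of such blocks. By Fubini's theorem,
\begin{align*}
\vol(\TT_C+\mathcal B)\le|\TT_C^0|\,\vol\mathcal B^0,
\end{align*}
where the last volume is taken in the subspace on which this block is zero.

The map $Z\mapsto L\transp ZL$ is a unipotent automorphism of that subspace. If $Z\in\mathcal B^0$ and $k\le r$, then (\ref{LU}) shows that column $k$ of $L\transp ZL$ is $O(\delta/|p_k|)$. Therefore
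\begin{align*}
\vol\mathcal B^0\ll\prod_{k=1}^r\Bigl(\frac\delta{|p_k|}\Bigr)^{g+1-k}=\frac{\delta^{rj+r(r+1)/2}}{|Q|^{j+1}\prod_{k<r}|\det C_k|}.
\end{align*}

Next let $\mathcal M=\ZZ^g/C\ZZ^g$, and let $\mathcal M'\cong\ZZ^j$ be the subgroup generated by the last $j$ basis vectors. The group $\TT_C^0$ is dual to $\Sym^2\mathcal M/\Sym^2\mathcal M'$. The map $\mathcal M\to\QQ^j$ given by $(v,y)\mapsto y-Y_2C_r^{-1}v$ has kernel $Q_2/Q_1$, and its image contains that of $\mathcal M'$ with index $H_2$. So $\mathcal M\cong\ZZ^j\oplus Q_2/Q_1$, and
\begin{align*}
|\TT_C^0|=H_2^{j+1}\,|Q_2/Q_1|^j\,s(Q_2/Q_1)=(|Q|/H_1)^{j+1}\,w(Q_2/Q_1).
\end{align*}
This proves (\ref{pair}).

\subsubsection{Summation} If $r=g$, then $Q_1=0$ and $Q_2=Q$. By (\ref{pair}) and Lemma \ref{border}, the nonsingular matrices $C$ contribute
\begin{align*}
\ll\delta^nS^g(S\delta)^{g(g-1)/2}=S^n\delta^{g^2}.
\end{align*}

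Now let $j\ge1$. We fix $C_r,Q_1,Q_2$ and count the triples $(Y_1,E,Y_2)$. Each $Y_i$ is determined by $\pi_i$ up to $O(1)$ possibilities, because $C_r^{-1}Y_1$ and $Y_2C_r^{-1}$ are bounded. There are at most $H_1^j$ choices for $\pi_1$. Take a reduced basis $y_1,\ldots,y_j$ of $\Lambda_1$, so that $|y_i|\ge1$ and $\prod|y_i|\ll H_1$. Each $Ey_i$ is an integer vector within $O(\delta|y_i|)$ of $y_i$. Hence the number of choices for $E$ is
\begin{align*}
\ll\prod_i(1+\delta|y_i|)^j\ll(1+\delta H_1)^j.
\end{align*}
The kernel of $\pi_2$ is now known, which leaves at most $|\End(Q/Q_2)|=H_2\,w(Q/Q_2)^2$ choices for $\pi_2$.

We can also count starting from $\pi_2$ and $E^{-1}$. The geometric mean of the two bounds shows that the number of triples is
\begin{align*}
\ll H_1^{j+1}(1+\delta S^{r/2})^j\,w(Q_1)\,w(Q/Q_2).
\end{align*}
We multiply this by (\ref{pair}). Two applications of Lemma \ref{groups} (3) give
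\begin{align*}
\sum_{Q_1\subset Q_2\subset Q}w(Q_1)\,w(Q_2/Q_1)\,w(Q/Q_2)\ll S^\eps w(Q).
\end{align*}
Summing over $C_r$ by Lemma \ref{border}, we find that the matrices of rank $r$ contribute
\begin{align*}
\ll S^\eps(1+\delta S^{r/2})^j\,\delta^{rg}S^{r(r+1)/2}=S^\eps(S^{-r/2}+\delta)^j\,(S^n\delta^{g^2})^{r/g}.
\end{align*}
The hypotheses imply $\delta^{-1}\le S\le\delta^{-2}$, so this is $\ll\delta^{1/3}$.\qed

\subsection{Proof of Theorem \ref{horo}}

Put $S=t\delta$. Then $S^n\delta^{g^2}=t^n\delta^{N-n}=c_0^n$. Since $\kappa>3$, we have $S\ge\delta^{-1}$ for small $\delta$. By Proposition \ref{return}, we may fix $c_0$ so that $\vol\mathcal E\le1/2$ for all small $\delta$. We claim that the map
\begin{align*}
(\TT\smallsetminus\mathcal E)\times P_{\delta/3}\to\Gamma\backslash G(\RR),\qquad(X,p)\mapsto\Gamma u(X)a_tp
\end{align*}
is injective.

Suppose that $u(X)a_tp=\gamma u(X')a_tp'$, with $\gamma=(A\ B\,;\,C\ D)\in\Gamma$. Write $pp'^{-1}=(A_0\ 0\,;\,C_0\ D_0)\in P_\delta$. Comparing first block columns gives $C=tC_0$ and $A-XC=A_0$. As $X\notin\mathcal E$, we must have $C=0$. Then $A_0=A$ is an integer matrix close to $\one$, so it equals $\one$. Thus $p=p'$ and $X=X'$ in $\TT$.

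Since $u(X)a_t=a_tu(tX)$, Haar measure in these coordinates is $t^n\,dX\,dp$, with $dp$ a right Haar measure on $P'(\RR)$. The image therefore has volume $\gg t^n\delta^{N-n}=c_0^n$.\qed

\section{Quantitative Zariski-density of the image of $\varphi_g$}

If $f$ is a regular function on $B_g$, then $f\circ\varphi_g=\sum_Tc_Te^{2\pi i\tr(T\tau)}$, where $T$ runs over the positive semi-definite half-integral matrices (see the proof of Lemma \ref{bounded}). The order at the cusp is
\begin{align*}
\ord_\infty(f\circ\varphi_g)=\min\{\tr T\mid c_T\ne0\}.
\end{align*}

\begin{theorem}\label{main}
Let $K\subset\HH_g$ be a compact set with non-empty interior, and let $K'\subset B_g(\CC)$ be compact. There is a constant $c$ such that, for every $d\ge1$ and every non-zero $f\in V_d$:
\begin{enumerate}
\item $\|f\|_{K'}\le\exp(cd^\kappa)\,\|f\circ\varphi_g\|_K$;
\item $\ord_\tau(f\circ\varphi_g)\le cd^\kappa$ for every $\tau\in K$;
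\item $\ord_\infty(f\circ\varphi_g)\le cd^\kappa$.
\end{enumerate}
\end{theorem}

If $N$ of the $F_i$ are algebraically independent, then by \ref{lower} the exponent $\kappa$ cannot be lowered in (3), nor at any point in (2). It cannot be lowered in (1) either, since (1) implies (2).

\begin{coro}\label{theta}
Let $h_1,\ldots,h_l$ be holomorphic near $\tau_0\in\HH_g$ and algebraic over the field $\varphi_g^*\CC(B_g)$. There is a constant $c$ such that, for every polynomial $P$ of degree $d\ge1$, the function $P(h_1,\ldots,h_l)$ is either zero or of order at most $cd^\kappa$ at $\tau_0$.
\end{coro}

The field $\varphi_g^*\CC(B_g)$ contains the Siegel modular forms of level one, and it is stable under differentiation by (\ref{hre}). So the corollary applies to modular forms of any level, to theta constants, and to their derivatives.

\subsection{Auxiliary results}

For a finite-dimensional space $W$ of regular functions on $B_g$, let $W^d$ be the span of the products of $d$ elements of $W$. Choose a finite-dimensional $P'$-stable space $V$ of regular functions containing $1,F_1,\ldots,F_m$. Then $V_d\subset V^d$.

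Fix a non-zero Siegel cusp form $\chi_0$ for $\Gamma$, of some weight $k$. It is an algebraic section of a power of the Hodge bundle (\cite{FC90} V.1), and this bundle is trivialized on $B_g$. Hence $\chi_0$ gives a regular function on $B_g$, namely
\begin{align*}
\chi(A\ B\,;\,C\ D)=(\det D)^{-k}\chi_0(BD^{-1}).
\end{align*}
From now on, $W=\chi V$. This space is again $P'$-stable.

\begin{lemma}\label{bounded}
For every $y>0$, the elements of $W$ are bounded on $G(\RR)u(iy\one)\subset\mathbf B_g$.
\end{lemma}

\begin{proof}
Evaluation at $\varphi_g(\tau)$ defines a holomorphic map $\Phi:\HH_g\to V^\vee$, periodic under $\Sym_g(\ZZ)$. Since $u(h\tau h\transp)=a(h)u(\tau)a(h)^{-1}$, we have $\Phi(h\tau h\transp)=\rho(h)\Phi(\tau)$ for $h\in\GL_g(\ZZ)$, where $\rho$ is an algebraic representation of $\GL_g$.

Koecher's argument now applies. If $T$ is not positive semi-definite, there are arbitrarily large $h$ with $\tr(h\transp Th)\le-c|h|^2$. By convergence, the Fourier coefficient of $\Phi$ at $h\transp Th$ is $O(e^{-c|h|^2})$. As $\rho(h)$ grows polynomially, the coefficient at $T$ is zero. In particular, $\Phi$ is bounded on Siegel's fundamental domain.

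We have $G(\RR)u(iy\one)=G(\RR)u(i\one)a_y$, so we may assume $y=1$. Modulo $\Gamma$, a point of $G(\RR)u(i\one)$ can be written $u(\tau)a(Y^{1/2})p$. Here $\tau=X+iY$ lies in the fundamental domain, and $p$ lies in the compact subgroup of $P'(\CC)$ obtained by conjugating the stabilizer of $i\one$ by $u(i\one)$. At such a point, the elements of $V$ are $O((\tr Y)^c)$, while $\chi$ decreases faster than any power of $\tr Y$ (\cite{klingen90} \S5).
\end{proof}

We shall use three classical results.

\smallskip
(a) \emph{Sadullaev} \cite{sadullaev83}. Let $Z$ be an irreducible affine variety, $K\subset Z$ a non-pluripolar compact set, and $E\subset Z$ a bounded set. Then $\|P\|_E\le e^{cd}\|P\|_K$ for all polynomials of degree at most $d$. We apply this to the Zariski closure of the image of $B_g$ in $W^\vee$, and obtain
\begin{align}\label{BW}
\|h\|_E\le e^{cd}\|h\|_K\qquad(h\in W^d)
\end{align}
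whenever $K\subset B_g(\CC)$ is compact and non-pluripolar and the elements of $W$ are bounded on $E$. The same holds with $V$ in place of $W$.

\smallskip
(b) \emph{Wongkew} \cite{wongkew93}. Let $Z\subset\RR^N$ be the zero set of a non-zero polynomial of degree at most $l$, and let $l\eta\le1$. The points of $[-1,1]^N$ within distance $\eta$ of $Z$ form a set of measure $\ll l\eta$.

\smallskip
(c) \emph{Brudnyi-Ganzburg} \cite{BG73}. If $I\subset\RR^N$ is a cube and $E\subset I$ has positive measure, then every real polynomial $P$ of degree at most $l$ satisfies $\|P\|_I\le(4N\vol I/\vol E)^l\|P\|_E$.

\subsection{Sampling on a horosphere}

\begin{prop}\label{sampling}
There is a constant $c_2\ge1$ with the following property. Let $E\subset B_g(\CC)$ be a set on which the elements of $W$ are bounded. Then there is $c$ such that, for $d\ge1$, $t=c_2d^{\kappa-1}$ and $h\in W^d$,
\begin{align*}
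\|h\|_E\le e^{cd}\sup_{X\in\TT}|h(u(X)a_tu(i\one))|.
\end{align*}
\end{prop}

\begin{proof}
Let $\Delta\subset\CC^N$ be the closed polydisc of radius $3$. We use charts $\psi:\Delta\to G(\CC)$ of the form $\psi(z)=x\exp(\sum z_k\xi_k)$, where $x\in G(\RR)$ and $(\xi_k)$ is a basis of the real Lie algebra. The basis is taken so small that $\psi$ is an embedding and $\psi(\Delta)u(i\one)\subset\mathbf B_g$. Since $\Gamma\backslash G(\RR)$ has finite volume, finitely many of the sets $\psi([-1,1]^N)$ cover it up to a set of volume $\sigma/2$. We fix such a finite family.

Let $\delta$ be small and $t=c_0\delta^{1-\kappa}$. By Theorem \ref{horo}, there is a chart in the family such that a proportion at least $\sigma'$ of $[-1,1]^N$ lies within distance $c\delta$ of $Z=\psi^{-1}(\Sigma_t)\cap\RR^N$. Here $\sigma'>0$ does not depend on $\delta$. Put $c_3=8N/\sigma'$, and cut $[-1,1]^N$ into equal cubes of a fixed side $\rho\le1/(2c_3)$. One of these cubes, say $I$, also has a proportion at least $\sigma'$ within distance $c\delta$ of $Z$. There are only finitely many possible pairs $(\psi,I)$.

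Let $h\ne0$, and normalize $H(z)=h(\psi(z)u(i\one))$ by $\|H\|_\Delta=1$. A real cube is not pluripolar in $\CC^N$. So (\ref{BW}) gives an integer $c_4$, independent of $E$, such that
\begin{align}\label{cube}
\|H\|_I\ge2^{-c_4d},\qquad\|h\|_E\le e^{cd}\|H\|_I.
\end{align}
Put $l=c_4d+2$, and let $P$ be the Taylor polynomial of degree $l$ of $H$ at the center of $I$. By Cauchy's inequalities, $|H-P|\le\rho^l$ on the concentric cube of side $2\rho$.

Let $\lambda=\|H\|_Z+\rho^l$. For small $\delta$, a point of $I$ within distance $c\delta$ of $Z$ either satisfies $|P|\le\lambda$, or lies within distance $c\delta$ of the real algebraic set $|P|^2=\lambda^2$. We now take $\delta=\eps_0/d$, with $\eps_0$ a sufficiently small constant; this defines $c_2$. By (b), the inequality $|P|\le\lambda$ then holds on a proportion at least $\sigma'/2$ of $I$. (This is trivial if $|P|^2-\lambda^2$ is the zero polynomial.) By (c) applied to $|P|^2$, we get $\|P\|_I\le c_3^l\lambda$. Hence
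\begin{align*}
\|H\|_I\le c_3^l\|H\|_Z+2(c_3\rho)^l\le c_3^l\|H\|_Z+\tfrac12\|H\|_I.
\end{align*}
The proposition follows from this and the second inequality in (\ref{cube}).
\end{proof}

\subsection{Proof of Theorem \ref{main} and of Corollary \ref{theta}}

\begin{proof}[Proof of Theorem \ref{main}]
Put $h=\chi^df\in W^d$ and $t=c_2d^{\kappa-1}$. The function $h_t(x)=h(xa_t^{-1})$ is also a non-zero element of $W^d$. For $y>0$, let
\begin{align*}
\mu(y)=\sup_{X\in\TT}|h(\varphi_g(X+iy\one))|=\sup_{X\in\TT}|h_t(u(X)a_tu(ity\one))|.
\end{align*}
Proposition \ref{sampling} applied to $h_t$ reads
\begin{align}\label{ht}
\|h_t\|_E\le e^{cd}\mu(1/t).
\end{align}
In particular $\mu(1/t)>0$. By Lemma \ref{bounded}, we may take for $E$ the image of $G(\RR)u(\frac i2\one)$. This gives $\mu(1/(2t))\le e^{cd}\mu(1/t)$.

The functions $z\mapsto h(\varphi_g(X+z\one))$ are holomorphic and periodic, so $\log\mu$ is convex by the three circles theorem. Its mean slope between $1/(2t)$ and $1/t$ is at least $-2cdt$, and $dt=c_2d^\kappa$. Hence
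\begin{align}\label{slope}
\mu(y)\ge\exp(-cd^\kappa y)\,\mu(1/t)\qquad(y\ge1/t).
\end{align}
On the other hand, $\mu(y)=O(\exp(-2\pi y\ord_\infty(f\circ\varphi_g)))$ as $y\to\infty$. This proves (3).

For (1), choose a connected, relatively compact open set $\Omega\subset\HH_g$ containing $K$ and all the points $X+i\one$ with entries of $X$ in $[0,1]$. Enlarge $K'$ so that it contains $\varphi_g(\Omega)$ and a closed ball $K''$ on which $\chi$ does not vanish. For each $x\in B_g(\CC)$, the function $\lambda\mapsto h_t(xa(\lambda\one))$ is a Laurent polynomial with exponents $O(d)$. Therefore
\begin{align*}
|h(x)|=|h_t(xa_t)|\le t^{cd}\sup_{|\lambda|=1}|h_t(xa(\lambda\one))|.
\end{align*}
Combining this with (\ref{ht}) and with (\ref{slope}) at $y=1$, we get $\|h\|_{K'}\le\exp(cd^\kappa)\mu(1)$.

The two constants theorem on $\Omega$ provides $\alpha\in(0,1)$, independent of $h$, such that
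\begin{align*}
\mu(1)\le\|h\circ\varphi_g\|_K^\alpha\,\|h\|_{K'}^{1-\alpha}.
\end{align*}
Thus $\|h\|_{K'}\le\exp(cd^\kappa/\alpha)\|h\circ\varphi_g\|_K$. To return to $f$, note that $\|h\circ\varphi_g\|_K\le e^{cd}\|f\circ\varphi_g\|_K$ and $\|f\|_{K''}\le e^{cd}\|h\|_{K'}$. Moreover $\|f\|_{K'}\le e^{cd}\|f\|_{K''}$, by (\ref{BW}) for $V$. This proves (1).

For (2), cover $K$ by finitely many closed balls $K_j$ such that the concentric balls $5K_j$ of five times the radius lie in $\HH_g$. If $f\circ\varphi_g$ has order $T$ at a point of $K_j$, then Schwarz's lemma gives $\|f\circ\varphi_g\|_{K_j}\le2^{-T}\|f\circ\varphi_g\|_{5K_j}$. By (1), $T\ll d^\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{theta}]
As $B_g$ is quasi-affine, we may assume that the $F_i$ generate $\CC(B_g)$. Identify $R=\CC[F_1,\ldots,F_m]$ with its pullback by $\varphi_g$, and choose $F\ne0$ in $R$ such that all the $Fh_i$ are integral over $R$. Fix a finite generating set of the $R$-module $R[Fh_1,\ldots,Fh_l]$.

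Multiplication by $h=F^dP(h_1,\ldots,h_l)$ acts on these generators by a matrix with entries in $V_{cd}$. So $h$ is a root of a monic polynomial with coefficients in $V_{c'd}$. If $h\ne0$, the lowest non-zero coefficient of this polynomial is divisible by $h$ in the ring of germs at $\tau_0$. We conclude by Theorem \ref{main} (2).
\end{proof}

\section{Multiplicity estimates for periods and for graphs of solutions}

Let $\CC[\tau]_{\le d}$ be the space of polynomials of degree at most $d$ on $\Sym_g$.

\begin{theorem}\label{graph}
There is a constant $c$, depending only on $F_1,\ldots,F_m$, with the following property. Let $U\subset\HH_g$ be open, let $\varphi:U\to B_g(\CC)$ be a solution of (\ref{hre}), and let $\tau_0\in U$. Then every non-zero $f\in\CC[\tau]_{\le d}\otimes V_d$ satisfies
\begin{align*}
\ord_{\tau_0}f(\tau,\varphi(\tau))\le cd^{\kappa+1}.
\end{align*}
\end{theorem}

We shall derive this from a statement about the Gauss-Manin connection $\nabla$. Let $A_{g,3}$ be the moduli space with symplectic level $3$ structure. Let $\mathcal S\subset A_{g,3}$ be an affine open subset, embedded in an affine space, which carries \'etale coordinates $x_1,\ldots,x_n$ and a symplectic-Hodge basis $b_0$ of the universal family.

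The variety $\mathcal X=\mathcal S\times G$ parametrizes all symplectic bases $b_0(s)\cdot h$ of de Rham cohomology. The connection lifts the $\partial/\partial x_i$ to commuting vector fields $\xi_1,\ldots,\xi_n$ on $\mathcal X$, which are invariant under right translation by $G$. We call their leaves \emph{horizontal}. Along a horizontal leaf, the entries of $h$ span the same space of functions as the periods of $b_0$.

For $k,d\ge1$, let $R_{k,d}$ be the space of functions on $\mathcal X$ of degree at most $k$ in the affine coordinates of $\mathcal S$ and at most $d$ in the entries of $h$. We have
\begin{align}\label{Rkd}
\dim R_{k,d}\asymp k^nd^N,\qquad\xi_iR_{k,d}\subset R_{k+c,d}.
\end{align}

\begin{theorem}\label{periods}
There is a constant $c$ such that, for all $k,d\ge1$, all $p\in\mathcal X$ and all non-zero $P\in R_{k,d}$, the restriction of $P$ to the horizontal leaf through $p$ has order at most $ckd^\kappa$ at $p$.
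\end{theorem}

By the dimension formula in (\ref{Rkd}), this bound is optimal up to the constant.

\subsection{The estimate at a generic point}

A point of $\mathcal S$ is called \emph{Hodge-generic} if its Mumford-Tate group is $\mathrm{GSp}_{2g}$. The other points lie in a countable union of proper subvarieties.

\begin{lemma}\label{AS}
Let $Z\subset\mathcal X$ be an irreducible subvariety, and let $U\subset Z$ be a connected complex submanifold of a horizontal leaf. If $\dim U>0$ and some point of $U$ lies over a Hodge-generic point, then $\dim Z\ge N+\dim U$.
\end{lemma}

\begin{proof}
The monodromy of $\nabla$ on $\mathcal S$ is Zariski-dense in the semisimple group $G$. The Ax-Schanuel theorem (\cite{BCFN} Theorem A; see also \cite{BT22}) states that, if $\dim Z<N+\dim U$, then the projection of $U$ lies in an irreducible subvariety $\mathcal S'\subset\mathcal S$ whose monodromy is not Zariski-dense in $G$.

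Since $\mathcal S'$ contains a Hodge-generic point, its connected algebraic monodromy group is normal in $G$ (\cite{andre92} Theorem 1), hence trivial. By the theorem of the fixed part, the period map is then constant on $\mathcal S'$. This contradicts $\dim U>0$.
\end{proof}

\begin{prop}\label{generic}
There is a constant $c_5$ such that, for every integer $T\ge c_5kd^\kappa$, the linear map $P\mapsto(\xi^\alpha P(p))_{|\alpha|<T}$ is injective on $R_{k,d}$ for some $p\in\mathcal X$.
\end{prop}

\begin{proof}
Suppose that this map is not injective for any $p$. Then it has a kernel over the field $\CC(\mathcal X)$. So there is a non-zero $P\in\mathcal O(\mathcal X)\otimes R_{k,d}$, which we regard as a function on $\mathcal X\times\mathcal X$, such that $\xi''^\alpha P$ vanishes on the diagonal for $|\alpha|<T$. Here $\xi'$ and $\xi''$ denote the vector fields acting on the first and second factors. The fields $\xi_i'+\xi_i''$ are tangent to the diagonal, so $\xi'^\alpha P$ also vanishes on it for $|\alpha|<T$. The point is that $\xi'^\alpha P$ still belongs to $\mathcal O(\mathcal X)\otimes R_{k,d}$.

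Put $T'=\lfloor(T-1)/(N+n)\rfloor$. For $0\le j\le N+n$, let $I_j$ be the ideal generated by the $\xi'^\alpha P$ with $|\alpha|\le jT'$. The heights of these ideals at the generic point of the diagonal form a non-decreasing sequence in $[1,N+n]$. Two consecutive heights are therefore equal, say to $l$. So for some $j$, the zero sets of $I_j$ and $I_{j+1}$ have a common irreducible component $\mathcal W$ of codimension $l$ which contains the diagonal. In particular $\mathcal W$ dominates both factors. Let $(\mathcal O,\mathfrak m)$ be the local ring of $\mathcal X\times\mathcal X$ along $\mathcal W$, and let $r$ be the generic rank of the span of the $\xi_i'$ in the normal bundle of $\mathcal W$. We claim that
\begin{align}\label{length}
\binom{T'+r}r\le\operatorname{length}(\mathcal O/I_j\mathcal O)\ll\sum_{\substack{a+b=l\\0\le a\le n,\ 0\le b\le N}}k^ad^b.
\end{align}

The upper bound is B\'ezout's inequality on the second factor, over the field $\CC(\mathcal X)$. Indeed, cut the product of the projective closures of $\mathcal S$ and $G$ successively by $l$ general linear combinations of the generators of $I_j$, keeping only the components that contain $\mathcal W$. These equations have bidegree $(k,d)$. Since $\mathcal O$ is regular, the resulting intersection multiplicity bounds the length.

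For the lower bound, renumber the $\xi_i'$ and choose $y_1,\ldots,y_r\in\mathfrak m$ with $\xi_i'y_{i'}\equiv\delta_{ii'}$ modulo $\mathfrak m$ for $i,i'\le r$. Use only multi-indices in these $r$ fields, and consider the ideals
\begin{align*}
\mathfrak q_e=\{f\in\mathcal O\mid\xi'^\alpha f\in\mathfrak m\text{ for }|\alpha|<e\}.
\end{align*}
By Leibniz's rule, $I_j\subset\mathfrak q_{T'+1}$, and the map $f\mapsto(\xi'^\alpha f\bmod\mathfrak m)_{|\alpha|=e}$ is $\mathcal O$-linear on $\mathfrak q_e$ with kernel $\mathfrak q_{e+1}$. The monomials of degree $e$ in the $y_i$ show that it is surjective. Summing over $e\le T'$ proves (\ref{length}).

If $r=n$, then (\ref{length}) gives $T'^n\ll k^nd^N$, that is, $T\ll kd^\kappa$.

Assume now that $r<n$. Choose a very general point $(p,z)\in\mathcal W$. Then $p$ lies over a Hodge-generic point, and the fiber $Z=\{p'\mid(p',z)\in\mathcal W\}$ is smooth of codimension $l$ in $\mathcal X$ near $p$. Near $p$, the horizontal vectors tangent to $Z$ form an involutive distribution of rank $n-r>0$ on $Z$. Let $U$ be an integral manifold of this distribution through $p$. Lemma \ref{AS} gives $N+n-l\ge N+n-r$, so $r=l$. By (\ref{length}), $T'\ll\max(k,d)$, and again $T\ll kd^\kappa$.
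\end{proof}

\subsection{Proof of Theorems \ref{periods} and \ref{graph}}

\begin{proof}[Proof of Theorem \ref{periods}]
Put $e=\dim R_{2k,2d}$ and $e'=\dim R_{k,d}$, so that $e\ll e'$. Choose a basis $P_1,\ldots,P_e$ of $R_{2k,2d}$ whose first $e'$ elements are multiples of $P$. By Proposition \ref{generic}, there are $T\asymp kd^\kappa$ and multi-indices $\alpha_1,\ldots,\alpha_e$ of length less than $T$ such that the generalized Wronskian
\begin{align*}
\mathcal D=\det(\xi^{\alpha_i}P_j)_{1\le i,j\le e}
\end{align*}
is a non-zero function on $\mathcal X$.

Right translation by $G$ commutes with the $\xi_i$ and preserves $R_{2k,2d}$. It acts on this space with determinant $1$, because $G$ has no non-trivial character. Hence $\mathcal D$ is $G$-invariant, that is, it is a function on $\mathcal S$. By (\ref{Rkd}), its degree is at most $e(2k+cT)$. By B\'ezout's inequality, its order at any point of $\mathcal S$ is $\ll eT$.

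Let $T_0$ be the order of $P$ at $p$ along the horizontal leaf. This leaf projects locally isomorphically onto $\mathcal S$. On it, each of the first $e'$ columns of the determinant vanishes at $p$ to order at least $T_0-T$. Therefore $e'(T_0-T)\ll eT$, and $T_0\ll T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Cover $A_{g,3}$ by finitely many open sets $\mathcal S$ as above. Let $P_g\subset G$ be the subgroup defined by $C=0$. The symplectic-Hodge bases over $\mathcal S$ are parametrized by $\mathcal S\times P_g$, which is \'etale over $B_g$. Near $\tau_0$, the solution $\varphi$ lifts to one of these varieties.

Consider the morphism
\begin{align*}
\Sym_g\times\mathcal S\times P_g\to\mathcal X,\qquad(Z,s,p)\mapsto\left(s,\ p\begin{pmatrix}\one&0\\-2\pi iZ&\one\end{pmatrix}\right).
\end{align*}
It is an isomorphism onto the open set where the lower right block $D$ is invertible. Thus $P=(\det D)^{cd}f$ is a non-zero element of $R_{c'd,c'd}$, for suitable integers $c$ and $c'$.

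In terms of bases, this morphism sends $(Z,(\omega,\eta))$ to $(\omega-2\pi i\,\eta Z,\eta)$. By \cite{fonseca17} Proposition 4.8, the basis attached to a solution of (\ref{hre}) satisfies $\nabla\eta=0$ and $\nabla\omega=2\pi i\,\eta\,d\tau$. Hence $(\omega-2\pi i\,\eta\tau,\eta)$ is horizontal. The graph of the lift of $\varphi$ is therefore an $n$-dimensional submanifold of a horizontal leaf, so it is open in that leaf. Theorem \ref{periods} applied to $P$ gives $\ord_{\tau_0}f(\tau,\varphi(\tau))\ll d^{\kappa+1}$.
\end{proof}

\end{document}
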